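\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{The}{Theorem}[section]
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Cor}[The]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[The]{Definition}
\newtheorem{Rem}[The]{Remark}
\numberwithin{equation}{section}
\newcommand{\ii}{{\bf i}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\J}{\mathcal J}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\oD}{\omega\!\cdot\! D}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title{Large KAM tori for the Kadomtsev--Petviashvili equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\bigskip
\centerline{\bf Abstract}
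\medskip
{\small We prove a KAM theorem for the KP-II equation on a two-torus of transcendental aspect ratio. Most finite-gap tori, with any number of gaps and with no smallness assumption, persist and are linearly stable under a class of reversible, translation invariant perturbations. The class contains the rotation term and certain nonlinearities with a derivative. No external parameters are used.}

\medskip
{\bf Keywords.} KAM theory; KP equation; Finite-gap solutions; Reducibility; Linear stability.

\section{Introduction and main results}

Consider a Hamiltonian $H_0(I)+\eps R(\theta,I)$ with finitely many degrees of freedom and a nondegenerate frequency map. By the theorem of Kolmogorov, Arnold and Moser, most of the unperturbed tori survive. They may lie anywhere in phase space, and the actions are the only parameters. For a PDE, the closest analogue is the persistence of the finite-gap tori of an integrable equation. We prove a theorem of this kind in two space dimensions.

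\textbf{KAM theory for PDEs.} In one space dimension the theory began with Kuksin and Wayne \cite{Ku89,W}. It now covers unbounded perturbations \cite{Ku00,KaP}, critical ones \cite{LY11} and quasi-linear ones \cite{BBM,BBHM}. For KdV, the persistence of large finite-gap tori is due to Kuksin \cite{Ku89,Ku00}; see also \cite{KaP,BKM}. In higher dimension we mention \cite{Bou,EK} for Schr\"odinger equations with bounded nonlinearity, and \cite{FMT} for three-dimensional gravity waves. The solutions found in these three papers are close to solutions of a linear equation.

\textbf{KAM theory for the KP equation.} Krichever constructed the finite-gap solutions of KP \cite{Kr77}. For KP-II he proved their density among periodic solutions, and he developed a formal perturbation theory based on squared eigenfunctions \cite{Kr89}. Hu, Xue and Yuan \cite[Table 2]{HXY} list both the existence and the long time stability of KAM tori for KP as unsolved. The closest result known to us is that of Liu, You and Yuan \cite{LYY}. They parametrize the small finite-gap solutions, and prove persistence under Hamiltonian perturbations in the cases shown in Table \ref{tab}.

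\begin{table}[h]
\centering
\caption{Persistence of finite-gap tori}\label{tab}
\begin{tabular}{|c|c|c|c|}\hline
Equation & Number of gaps & Amplitude & Reference\\\hline
KdV & any & any & \cite{Ku89,Ku00}\\\hline
KP-I & $1,2$ & small & \cite{LYY}\\\hline
KP-II & $1$ & small & \cite{LYY}\\\hline
KP-II & any & any & Theorem \ref{main}\\\hline
\end{tabular}
\end{table}

Let $\mu>0$ and $\mathbb T^2_\mu=\R/2\pi\Z\times\R/2\pi\mu^{-1}\Z$, and let $\av{\cdot}_x$ denote the mean over $x$. For $\beta\in\R$ we study
\begin{equation}\label{KP}
u_t+u_{xxx}+6uu_x+3\partial_x^{-1}u_{yy}+\eps\big(\partial_xQ(u)-\beta\partial_x^{-1}u\big)=0,\qquad \av u_x=0,
\end{equation}
on $\mathbb T^2_\mu$. The Fourier modes and the linear frequencies are
\[
\K=\{k=(m,n)\in\Z\times\mu\Z:\ m\ne0\},\qquad \Omega(k)=m^3-3n^2/m .
\]
We write $m(k)=m$, $p=n/m$ and $|k|_*=|m|+|p|$. Two difficulties occur together. The nonlinearity is unbounded. Also, the differences $\Omega(m,n+\mu)-\Omega(m,n)=-6\mu p-3\mu^2/m$ are dense in $\R$, so no spectral gap compensates for it.

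\begin{defn}\label{adm}
A nonlinearity
\[
\widehat{Q(u)}(k)=\sum_{d\ge1}\ \sum_{k_1+\dots+k_d=k}q_d(k_1,\dots,k_d)\hat u(k_1)\cdots\hat u(k_d)
\]
is \emph{admissible} if the $q_d$ are symmetric and there are functions $c_d(k_2,\dots,k_d)$, with $c_1=0$, and constants $C_d$, with $\sum C_dR^d<\infty$ for all $R>0$, such that:
\begin{enumerate}
\item $q_d$ and $c_d$ are real, bounded by $C_d$, and unchanged when all arguments change sign;
\item $c_d=0$ whenever $m(k_2)+\dots+m(k_d)=0$;
\item $|q_d-c_d|\le C_d(1+|k_2|+\dots+|k_d|)^4\,|m(k_1)|^{-4}$.
\end{enumerate}
\end{defn}

Thus $Q'(u)$ is multiplication by a function of zero $x$-mean, plus an operator that is smoothing in $x$. No smoothing in $y$ is required. The admissible $Q$ form a vector space. For every real entire $f$ with $f(0)=0$, it contains the following two examples.
\begin{itemize}
\item $Q(u)=(1-\partial_x^2)^{-1}f\big((1-\partial_x^2)^{-1}u\big)$, with $c_d=0$. This perturbation is Hamiltonian.
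\item $Q(u)=f(u)-\av{f'(u)}_xu$, for which $\partial_xQ=(f'(u)-\av{f'(u)}_x)u_x$ is unbounded. For $f=u^d$, $q_d$ equals $1$ minus the number of $i$ with $\sum_{i'\neq i}m(k_{i'})=0$, and $c_d$ is obtained by counting only $i=1$. The other $i$ contribute only if $|m(k_1)|\le|k_2|+\dots+|k_d|$. For $f=u^3$ this perturbation is Hamiltonian.
\end{itemize}

Fix distinct sites $\kappa_j=(m_j,n_j)\in\K$, $1\le j\le\nu$, with $m_j>0$, and put ${\bf m}=(m_j)$, ${\bf n}=(n_j)$. For $\eps=0$, equation \eqref{KP} has the finite-gap solutions
\[
u=U_r(\varphi+\omega(r)t+{\bf m}x+{\bf n}y),\qquad \varphi\in\mathbb T^\nu,\quad r\in(0,\infty)^\nu ,
\]
which are described in Section \ref{s4}. The number $r_j$ is half the length of the $j$-th gap. It is not assumed to be small.

\begin{The}\label{main}
Let $\mu$ be transcendental, $Q$ admissible and $\beta\in\R$. Let $\nu\geq1$ and the sites $\kappa_j$ be arbitrary, and let $\Pi\subset(0,\infty)^\nu$ be compact. For every $\eta>0$ there are $\eps_*,\rho,C>0$ such that for $|\eps|\le\eps_*$ there is a closed set $\Pi_\eps\subset\Pi$, with ${\rm Meas}\,(\Pi\setminus\Pi_\eps)\le\eta$, on which the following holds.

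\emph{(1) Persistence.} The vector $\omega=\omega(r)$ is rationally independent. There is a real analytic function $U$ on $\mathbb T^\nu$, with $\partial_{\theta_1}U,\dots,\partial_{\theta_\nu}U$ linearly independent and
\[
\sup_{|\im\theta|\le\rho}|U(\theta)-U_r(\theta)|\le C|\eps|^{1/2},
\]
such that $u=U(\varphi+\omega t+{\bf m}x+{\bf n}y)$ solves \eqref{KP} for every $\varphi\in\mathbb T^\nu$.

\emph{(2) Linear stability.} The equation linearized at $u$ is reduced to constant coefficients by a quasi-periodic change of variables, which is an isomorphism in every Sobolev norm. For $s\ge0$, each solution in $H^s(\mathbb T^2_\mu)$ of the linearized equation has the form
\[
v(t)=t\sum_{j=1}^\nu\xi_j\,\partial_{\varphi_j}u(t)+\tilde v(t),\qquad |\xi|+\sup_{t\in\R}\|\tilde v(t)\|_{H^s}\le C_s\|v(0)\|_{H^s}.
\]
\end{The}

For $Q=0$, \eqref{KP} is the rotation-modified KP equation of Grimshaw \cite{Gr}. A scaling removes the smallness of the rotation.

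\begin{Cor}\label{cor}
Let $\mu$ be transcendental. For every $\beta\in\R$ and $\nu\ge1$, the equation $(u_t+u_{xxx}+6uu_x)_x+3u_{yy}=\beta u$ on $\mathbb T^2_\mu$ has analytic quasi-periodic solutions with $\nu$ independent frequencies and arbitrarily large amplitude.
\end{Cor}

\begin{Rem}
Theorem \ref{main} answers the existence question of \cite{HXY} for the perturbations in \eqref{KP}. It gives linear stability, but not nonlinear stability for long times. It does not cover KP-I or perturbations depending explicitly on $(x,y)$, and we do not claim that our class of perturbations contains that of \cite{LYY}.
\end{Rem}

\begin{Rem}
The perturbation $\partial_xf(u)$ is covered only after the mean transport $\av{f'(u)}_xu_x$ is subtracted. There is a heuristic reason for this. With that term present, linear waves with large $m$ follow the trajectories of the Hamiltonian $3p^2+\eps\av{f'(u)}_x(t,y)$. This is a quasi-periodically forced pendulum, whose chaotic zones should obstruct reducibility. We do not prove this.
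\end{Rem}

The proof has three steps.

{\bf Step 1}: In Section \ref{s6} we conjugate the equation linearized at an \emph{arbitrary} profile to a diagonal one, up to a remainder whose $k$-th column has size
\begin{equation}\label{h}
h_k=\min\{1,\ (1+|p|)^4|m|^{-3}\}.
\end{equation}
Regularizing before diagonalizing is the strategy of \cite{BBM}. Here the remainder need not decay when $|p|$ is large, because those modes are not resonant. For bounded $p$ the divisors are dense, and four successive solvability conditions have to be met. They all hold, by a cancellation specific to KP.

{\bf Step 2}: In Sections \ref{s2} and \ref{s3} we run a single quadratic iteration that corrects the torus and reduces the linearized equation. As in \cite{BBHM,FMT}, the Melnikov conditions lose derivatives, and as in \cite{LY14,FMT} we rely on momentum conservation. The loss is exactly $h_k$. This is affordable because $\sum h_k$ converges over each sector $|p|\le P$. Differentiation in the parameter costs one more factor $h_k$, and our norms are graded accordingly. The tangential directions are handled by symmetry, in the spirit of \cite{BB}.

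{\bf Step 3}: In Section \ref{s4} we verify the hypotheses for finite-gap tori. The plan is that of Kuksin for KdV \cite{Ku00}: use a Floquet basis, and derive nondegeneracy from the small-gap limit by analyticity. The squared eigenfunction basis and the counting of zeros on ovals come from \cite{Kr89}. We represent the spectral curve by a slit half-plane. This gives analytic coordinates on the whole family, and estimates that are uniform in $k$.

\section{KAM theorem}\label{s2}

\subsection{Preliminary}

\subsubsection{The equation for the profile}

For $\ell\in\Z^\nu$, let $|\ell|$ be the Euclidean norm, $\av\ell=1+|\ell|$, and $\pi\ell=\sum\ell_j\kappa_j=(\ell_x,\ell_y)$. We write $D_j,D_x,D_y,\oD,\av D$ for the multipliers $\ell_j,\ell_x,\ell_y,\omega\cdot\ell,\av\ell$.

A \emph{profile} is a series $U(\theta)=\sum U_\ell e^{\ii\ell\cdot\theta}$ with real coefficients and $U_\ell=0$ when $\ell_x=0$. It is even or odd if $U_{-\ell}=\pm U_\ell$. Even profiles are real valued. The nonlinearity $Q$ acts on profiles, with the mode $\ell$ carrying the wave vector $\pi\ell$.

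Put $\Omega_\eps(k)=\Omega(k)-\eps\beta/m$. For even $U$, the function $u=U(\varphi+\omega t+{\bf m}x+{\bf n}y)$ solves \eqref{KP} if
\begin{equation}
\F_\eps(U):=\big(\oD-\Omega_\eps(\pi D)\big)U+D_x\big(3U^2+\eps Q(U)\big)=0 .
\end{equation}
The map $\F_\eps$ takes even profiles to odd ones. In the Fourier basis $(e_k)_{k\in\K}$, the equation linearized at $u$ is $v_t=\ii H(\varphi+\omega t)v$. Here $H=H_\eps(U)=\sum H(\ell)e^{\ii\ell\cdot\varphi}$, and the only nonzero entries are
\begin{equation}\label{H}
H(\ell)_{k+\pi\ell,k}=\Omega_\eps(k){\bf 1}_{\ell=0}-(m+\ell_x)\big(a_\ell+\eps K(\ell,k)\big).
\end{equation}
The function $a$ is $6U$ plus $\eps$ times the part of $Q'(U)$ that comes from the $c_d$, and $K$ is the part that comes from the $q_d-c_d$. By Definition \ref{adm}, $a$ is an even profile and $K(\ell,k)=O(m^{-4})$. More precisely, for every $b\ge0$ and uniformly in $\rho\ge0$, both $a_\ell$ and $m^4K(\ell,k)$ are entire functions of $U$, bounded on bounded sets, from the norm $\sum\av\ell^{b+4}e^{\rho|\ell|}|U_\ell|$ to the norm $\sum\av\ell^be^{\rho|\ell|}\sup_k|\cdot|$.

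\subsubsection{Some notations}

Let $\J$ consist of the \emph{normal} indices $k\in\K\setminus\{\pm\kappa_j\}$ and of $2\nu$ \emph{tangential} indices, with basis vectors $e_j^\pm$. Put $E^\pm={\rm span}\{e^\pm_j\}$. An index $\alpha\in\K$ has momentum $k(\alpha)=\alpha$ and the weight \eqref{h}. A tangential index has momentum $0$ and weight $1$. Define $Pe_k=e_{-k}$ and $Pe_j^\pm=\pm e_j^\pm$.

\begin{defn}
A \emph{family} is a series $A=\sum A(\ell)e^{\ii\ell\cdot\varphi}$ of real matrices, with rows and columns indexed by $\K$ or $\J$, such that $A(\ell)_{\alpha'\alpha}=0$ unless $k(\alpha')=k(\alpha)+\pi\ell$. It is even or odd if $PA(\ell)P=\pm A(-\ell)$. Set
\[
|A|_{\rho,s}=\sum_\ell e^{\rho|\ell|}\sup_\alpha h_\alpha^{-s}\sum_{\alpha'}|A(\ell)_{\alpha'\alpha}| .
\]
If $A$ depends on $\omega$, set
\[
\|A\|_{\rho,s}=\sup_\omega|A|_{\rho,s}+\sup_{\omega\ne\omega'}|\Delta A|_{\rho,s-1},\qquad \Delta A=\frac{A(\omega)-A(\omega')}{|\omega-\omega'|}.
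\]
A \emph{vector} is a family with a single column, of momentum $0$ and weight $1$, on which $P=1$. For vectors we drop the subscript $s$.
\end{defn}

Profiles are the vectors with rows in $\K$, and $\F'_\eps(U)=\oD-H_\eps(U)$. The family $H$ is odd. Products of families are estimated in Lemma \ref{prod}. Identities involving unbounded diagonal matrices are read entrywise. The sums in them converge absolutely, because the diagonal entries grow polynomially.

A \emph{normal form} is a constant odd family $N$ on $\J$ such that
\[
Ne_k=\lambda_ke_k,\qquad NE^-=0,\qquad N|_{E^+}=M:E^+\to E^- .
\]
In particular the $\lambda_k$ are real. We put $\lambda_\alpha=0$ for tangential $\alpha$. A \emph{triple} is $(\ell,\alpha,\alpha')\in\Z^\nu\times\J\times\J$ with $\ell\neq0$ and $k(\alpha')=k(\alpha)+\pi\ell$. Its \emph{divisor} is
\[
d=\omega\cdot\ell+\lambda_\alpha-\lambda_{\alpha'} .
\]
Let $1_\perp$, with columns in $\J$ and rows in $\K$, be the identity on normal indices and zero on tangential ones. We write $|m|$ and $m^{-1}$ for the corresponding diagonal matrices, equal to $1$ and $0$ respectively on tangential indices.

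\subsection{The abstract results}

Let $O\subset\R^\nu$ be a closed ball of frequencies, and let $\rho_0>0$.

{\bf Assumption A: Unperturbed tori.} There are even profiles $U^0(\omega)$, Lipschitz on $O$ in the norm $|\cdot|_{3\rho_0}$, with $\F_0(U^0)=0$.

{\bf Assumption B: Floquet basis.} There are an even invertible family $\Phi^0$, with columns in $\J$ and rows in $\K$, and a normal form $N^0$ with $N^0e_j^+=e_j^-$, such that
\[
\oD\,\Phi^0-H_0(U^0)\Phi^0+\Phi^0N^0=0,\qquad \Phi^0e_j^-=D_jU^0 .
\]
The families $\Phi^0$, $(\Phi^0)^{-1}$ and $(\Phi^0-1_\perp)|m|$ are bounded and Lipschitz on $O$ in the norm $|\cdot|_{3\rho_0,0}$.

{\bf Assumption C: Frequencies.} The functions $\lambda^0_k-\Omega(k)$ are uniformly bounded and uniformly Lipschitz. There is $c>0$ such that each triple satisfies
\[
{\rm Lip}\,\lambda^0_\alpha+{\rm Lip}\,\lambda^0_{\alpha'}\le|\ell|/2\qquad\text{or}\qquad\inf_O|\omega\cdot\ell+\lambda^0_\alpha-\lambda^0_{\alpha'}|\ge c .
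\]

\begin{The}[KAM theorem]\label{kam}
Suppose A, B and C hold and $\eps$ is small. Then there is a closed set $O_\eps\subset O$ with ${\rm Meas}\,(O\setminus O_\eps)\le C|\eps|^{1/40}$ and the following property. For $\omega\in O_\eps$ there are an even profile $U$, an even invertible family $\Phi$ and a normal form $N$ such that
\[
\F_\eps(U)=0,\qquad \oD\,\Phi-H_\eps(U)\Phi+\Phi N=0,
\]
\[
|U-U^0|_{\rho_0/2}+|\Phi^{\pm1}-(\Phi^0)^{\pm1}|_{\rho_0/2,0}\le C|\eps|^{1/2}.
\]
No divisor of $N$ vanishes. The vectors $\Phi^{-1}D_jU$ are constant and form a basis of $E^-$.
\end{The}

The proof uses the next result, which is proved in Section \ref{s6}.

\begin{Pro}[Regularization]\label{reg}
There is $b>0$ with the following property. Fix $\Lambda>0$. Let $0<\rho\le2\rho_0$, $\omega\in O$, $|\eps|\le1$, and let $U$ be an even profile with $|\av D^bU|_\rho\le\Lambda$. Then there are an even invertible family $G$ and an odd family $W$ on $\K$, both independent of $\rho$, such that
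\begin{equation}\label{GW}
\oD\,G-H_\eps(U)G+G(\Omega_\eps+W)=0 .
\end{equation}
As functions of $(U,\omega,\eps)$, the families $G^{\pm1}$ and $(G-1)|m|$ in the norm $|\cdot|_{\rho,0}$, and $W$ in the norm $|\cdot|_{\rho,1}$, are bounded together with their first two derivatives, uniformly in $\rho$.
\end{Pro}

\section{Proof of Theorem \ref{kam}}\label{s3}

\subsection{Derivation of the homological equations}

Take $\Lambda=1+\sup_O|\av D^bU^0|_{2\rho_0}$ in Proposition \ref{reg}, and write $G_\eps(U)$, $W_\eps(U)$. We omit the subscript $\eps$ when no confusion arises. For profiles $U,U'$ in this ball with bounded Lipschitz norms, the bounds on second derivatives give
\begin{equation}\label{lip}
\|G(U)^{\pm1}-G(U')^{\pm1}\|_{\rho,0}+\|W(U)-W(U')\|_{\rho,1}\le C\|\av D^b(U-U')\|_\rho .
\end{equation}
The iterative constants are
\[
\epsilon_0=C_0|\eps|,\quad \epsilon_{i+1}=\epsilon_i^{3/2},\quad \eta_i=\epsilon_i^{1/40},\quad \rho_i=\tfrac12\rho_0(1+2^{-i}),\quad \sigma_i=\tfrac1{100}(\rho_i-\rho_{i+1}).
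\]
Put $\Psi_0=G_0(U^0)^{-1}\Phi^0$ and $N_0=N^0-\eps\beta m^{-1}$.

At step $i$ we assume that, on a closed set $O_i\subset O$, we have an even profile $U_i$, an even invertible family $\Psi_i$, a normal form $N_i$ and an odd family $R_i$ such that
\begin{gather}
\oD\,\Psi_i-(\Omega_\eps+W(U_i))\Psi_i+\Psi_i(N_i+R_i)=0,\label{I1}\\
\|\F(U_i)\|_{\rho_i}+\|R_i\|_{\rho_i,1}\le\epsilon_i,\label{I2}\\
\|\av D^b(U_i-U^0)\|_{\rho_i}+\|\Psi_i^{\pm1}-\Psi_0^{\pm1}\|_{\rho_i,0}+\|N_i-N_0\|_{\rho_i,1}\le\sum_{i'<i}\epsilon_{i'}^{1/2}.\label{I3}
\end{gather}

These hypotheses hold for $i=0$ with $O_0=O$, $U_0=U^0$ and
\[
R_0=\Psi_0^{-1}\big[(W_\eps(U^0)-W_0(U^0))\Psi_0-\eps\beta(m^{-1}\Psi_0-\Psi_0m^{-1})\big].
\]
Indeed, $\Psi_0$ may be replaced by $\Psi_0-1_\perp$ in the commutator. The normal columns of $\Psi_0-1_\perp$ are $O(|m|^{-1})$, and the commutator multiplies them by $(m+\ell_x)^{-1}-m^{-1}=O(\av\ell^2m^{-2})$. Since $h_k\ge|m|^{-3}$, we get $\|R_0\|_{\rho_0,1}\le C|\eps|$. Also $\|\F_\eps(U^0)\|_{\rho_0}\le C|\eps|$. This fixes $C_0$.

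Put $\Phi_i=G(U_i)\Psi_i$. By \eqref{GW} and \eqref{I1}, every vector $w$ satisfies
\begin{equation}\label{conj}
\F'(U_i)\Phi_iw=\Phi_i(\oD-N_i-R_i)w .
\end{equation}
We correct the torus by solving
\begin{equation}\label{hom1}
(\oD-N_i)w=-\Phi_i^{-1}\F(U_i),\qquad U_{i+1}=U_i+\Phi_iw .
\end{equation}
If $U_i$ is replaced by $U_{i+1}$, then \eqref{I1} still holds with $R_i$ replaced by
\[
R'=R_i+\Psi_i^{-1}\big(W(U_{i+1})-W(U_i)\big)\Psi_i .
\]
We then correct the basis by solving
\begin{equation}\label{hom2}
\oD\,S-N_iS+SN_i=R'-R'(0),\qquad \Psi_{i+1}=\Psi_i(1+S),
\end{equation}
where $R'(0)$ is the coefficient with $\ell=0$.

\subsection{Solving the homological equations}

Let $\tau=\nu+11$. Let $O_{i+1}$ be the set of $\omega\in O_i$ at which the divisors of $N_i$ satisfy
\begin{equation}\label{mel}
|d|\ge\eta_i\av\ell^{-\tau}h_\alpha\qquad\text{for all triples }(\ell,\alpha,\alpha').
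\end{equation}
We write $X\lessdot Y$ for $X\le C^{i+1}Y$, with $C$ independent of $i$ and $\eps$. Thus fixed powers of $\sigma_i^{-1}$ are $\lessdot1$. Each product, derivative or homological equation below uses up $\sigma_i$ of the analyticity width. Fewer than $100$ such operations are composed, so the width stays above $\rho_{i+1}$, and we omit it from the notation.

\begin{Lem}\label{solve}
On $O_{i+1}$ the following holds.

(1) If $R$ is an odd family with $R(0)=0$, then $\oD\,S-N_iS+SN_i=R$ has an even solution with $\|S\|_{0}\lessdot\eta_i^{-4}\|R\|_{1}$.

(2) If $g$ is an odd vector, then $(\oD-N_i)w=g$ has an even solution with $\|w\|\lessdot\eta_i^{-4}\|g\|$.
\end{Lem}

\begin{proof}
Put $S(0)=0$. For $\ell\ne0$ and two normal indices, the entry of $S$ is that of $R$ divided by $d$. By \eqref{I3} and Assumption C, $|\Delta d|\le C\av\ell$. Hence, entrywise,
\[
|S|\le\frac{\av\ell^\tau|R|}{\eta_ih_\alpha},\qquad
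|\Delta S|\le\frac{\av\ell^\tau|\Delta R|}{\eta_ih_\alpha}+\frac{C\av\ell^{2\tau+1}|R|}{\eta_i^2h_\alpha^2}.
\]
Now $R$ is measured against $h_\alpha$ and $\Delta R$ against $1$. So $S$ is bounded against $1$ and $\Delta S$ against $h_\alpha^{-1}$, as required.

On a block that involves tangential indices, the operator to be inverted is $d-\mathcal N$, where $\mathcal N$ is bounded, Lipschitz and satisfies $\mathcal N^3=0$. Its inverse is $d^{-1}+d^{-2}\mathcal N+d^{-3}\mathcal N^2$. On such a block $h_\alpha\ge c\av\ell^{-3}$. So the inverse and its Lipschitz constant are at most $\eta_i^{-4}$ times a fixed power of $\av\ell$. This proves (1), and also (2) for $\ell\ne0$.

Finally, $g(0)$ has momentum $0$ and is odd, so $g(0)\in E^-$. We take $w(0)=-M_i^{-1}g(0)\in E^+$. This is possible because $M_i$ is close to $M^0$ by \eqref{I3}. The parities of $S$ and $w$ follow from uniqueness, since $\oD$ and $N_i$ both reverse parity.
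\end{proof}

\subsection{The new normal form and the new perturbation}

By Lemmas \ref{solve} and \ref{prod}, both $w$ and $\av D^b(U_{i+1}-U_i)$ have norm $\lessdot\eta_i^{-4}\epsilon_i$. By \eqref{conj} and \eqref{hom1}, $\F(U_{i+1})$ equals $-\Phi_iR_iw$ plus the quadratic Taylor remainder of $D_x(3U^2+\eps Q(U))$. Together with \eqref{lip}, this gives
\begin{equation}\label{e1}
\|\F(U_{i+1})\|\lessdot\eta_i^{-8}\epsilon_i^2,\qquad \|R'\|_1\lessdot\eta_i^{-4}\epsilon_i,\qquad \|S\|_0\lessdot\eta_i^{-8}\epsilon_i .
\end{equation}
In particular, $1+S$ is invertible by Lemma \ref{prod}.

The matrix $R'(0)$ preserves momentum and is odd. So it is diagonal on normal indices, and it maps $E^\pm$ to $E^\mp$. Write $R'(0)=\hat N+Z$, where $Z$ is the block from $E^-$ to $E^+$. Then $N_{i+1}=N_i+\hat N$ is a normal form. By \eqref{hom2}, identity \eqref{I1} holds at step $i+1$ with
\begin{equation}\label{e2}
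R_{i+1}=Z+(1+S)^{-1}\big(R'S-SR'(0)\big),\qquad \|R_{i+1}-Z\|_1\lessdot\eta_i^{-12}\epsilon_i^2 .
\end{equation}

It remains to show that $Z$ is also quadratically small. Since $\F$ commutes with translations of $\theta$, we have $\F'(U)D_jU=D_j\F(U)$. Put $w_j=\Phi_{i+1}^{-1}D_jU_{i+1}$. Then \eqref{conj} at step $i+1$ gives
\begin{equation}\label{wj}
(\oD-N_{i+1}-R_{i+1})w_j=\Phi_{i+1}^{-1}D_j\F(U_{i+1}).
\end{equation}
Take the $E^+$ component of the coefficient with $\ell=0$. The term $(\oD-N_{i+1})w_j$ contributes nothing to it. By \eqref{e1} and \eqref{e2}, we obtain $\|Zw_j(0)\|\lessdot\eta_i^{-12}\epsilon_i^2$.

The vector $w_j$ is odd, so $w_j(0)\in E^-$. Since $\Phi^0e_j^-=D_jU^0$, \eqref{I3} and \eqref{e1} give $\|w_j(0)-e_j^-\|\le C\epsilon_0^{1/2}$. Here $C$ is independent of $i$, because we may pass from width $\rho_0/2$ to width $\rho_0/4$. Therefore $\|Z\|_1\lessdot\eta_i^{-12}\epsilon_i^2$.

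We have $\eta_i^{-12}\epsilon_i^2=\epsilon_i^{17/10}$ and $\eta_i^{-8}\epsilon_i=\epsilon_i^{4/5}$. So \eqref{I2} and \eqref{I3} hold at step $i+1$ for all $i$, provided $\eps$ is small.

\subsection{Measure estimate}

\begin{Lem}\label{meas}
${\rm Meas}\,(O_i\setminus O_{i+1})\le C\eta_i$.
\end{Lem}

\begin{proof}
By \eqref{I3}, the eigenvalues of $N_i$ differ from those of $N^0$ by $O(\epsilon_0^{1/2})$ in Lipschitz norm. So a triple that satisfies the second alternative in Assumption C never violates \eqref{mel}. For any other triple,
\[
|d(\omega)-d(\omega')|\ge|\omega-\omega'|/4
\]
whenever $\omega,\omega'\in O_i$ and $\omega-\omega'$ is parallel to $\ell$. By Fubini's theorem, such a triple removes measure at most $C\eta_i\av\ell^{-\tau}h_\alpha$.

Fix $\ell\ne0$. If $\pi\ell=0$, all divisors equal $\omega\cdot\ell$, and the single condition with $h_\alpha=1$ implies the others. Let $\pi\ell\ne0$. There are $O(|\ell|^6)$ triples that contain a tangential index or have $\alpha=k$ with $|k|_*\le C|\ell|^2$. For the remaining triples,
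\[
d=\omega\cdot\ell+\Omega(k)-\Omega(k+\pi\ell)+O(1).
\]
If $\ell_x\ne0$, then $|d|\ge1$ by Lemma \ref{big}. If $\ell_x=0$, then $|\ell_y|\ge\mu$ and
\[
d=\omega\cdot\ell+6p\ell_y+3\ell_y^2/m+O(1),
\]
so $|d|\ge1$ unless $|p|\le C|\ell|^2$. Finally,
\[
\sum_{|p|\le C|\ell|^2}h_k\le C\sum_{m\ne0}|m||\ell|^2\cdot\frac{|\ell|^8}{|m|^3}\le C|\ell|^{10}.
\]
The total measure removed is at most $C\eta_i\sum_\ell\av\ell^{10-\tau}\le C\eta_i$.
\end{proof}

\subsection{Convergence}

Let $O_\eps=\bigcap O_i$. Lemma \ref{meas} gives the bound on its measure. On $O_\eps$, the sequences $\av D^bU_i$, $\Psi_i^{\pm1}$ and $N_i-N_0$ converge at width $\rho_0/2$, with increments at most $\epsilon_i^{1/2}$. Let $U,\Psi,N$ be the limits of $U_i,\Psi_i,N_i$, and put $\Phi=G(U)\Psi$. The two equations and the estimate in Theorem \ref{kam} follow from \eqref{GW} and \eqref{I1}--\eqref{I3}.

A divisor of $N$ differs from that of $N_i$ by $O(\epsilon_i^{1/2})=o(\eta_i)$. So it is nonzero by \eqref{mel}. In the limit, \eqref{wj} reads $(\oD-N)\Phi^{-1}D_jU=0$. Hence $\Phi^{-1}D_jU$ is constant. It lies in $E^-$ and is close to $e_j^-$. This proves Theorem \ref{kam}. \qed

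\section{The finite-gap tori}\label{s4}

\subsection{The slit half-plane}

For $c\in\R^\nu$ and $r\in(0,\infty)^\nu$, put $\zeta_j=c_j+\ii m_j$ and consider the horizontal slits $\gamma_j=[\zeta_j-r_j,\zeta_j+r_j]$. We assume that they are disjoint. Let $\D$ be the upper half-plane with the slits removed. Define $z_j(\zeta)$ by
\[
\zeta=\zeta_j+\tfrac12r_j(z_j+z_j^{-1}),\qquad|z_j|<1 .
\]
The two sides of $\gamma_j$ form the circle $|z_j|=1$.

Let $\Sigma$ be the double of $\D$. It is obtained from the sphere cut along all $\gamma_j$ and $\bar\gamma_j$ by gluing each boundary point to its mirror image, and it has genus $\nu$. The $a$-cycles go counterclockwise around the $\gamma_j$. The $b$-cycles are disjoint paths from $\bar\gamma_j$ to $\gamma_j$, symmetric about $\R$.

We use the following fact twice.

\smallskip
$(*)$ If $F$ is single valued and holomorphic near $|z_j|=1$, and $\im F$ is constant on this circle, then the mean of $\im F$ on each nearby concentric circle equals that constant.

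\begin{Lem}\label{slit}
For each real polynomial $F_0$ there is a holomorphic function $F$ on $\D$ with the following properties. It extends holomorphically in $z_j$ across $|z_j|=1$. Its imaginary part vanishes on $\R$ and is constant on each slit. At infinity, $F-F_0$ is a Laurent series with real coefficients which starts at $\zeta^{-2}$.

The function $F$ is real analytic in $(c,r)$, also near $r=0$ if the $\zeta_j$ are distinct. As $r\to0$, away from the $\zeta_j$,
\begin{equation}\label{dip}
F=F_0+\sum_j r_j^2F_j+O(|r|^3),\qquad F_j(\zeta)=\frac{m_j\im F_0'(\zeta_j)}{(\zeta-c_j)^2+m_j^2},
\end{equation}
and
\begin{equation}\label{dip2}
\im F|_{\gamma_j}=\im\Big[F_0+\tfrac14r_j^2F_0''+\sum_{i\ne j}r_i^2F_i\Big](\zeta_j)+O(|r|^3).
\end{equation}
\end{Lem}

\begin{proof}
We look for
\[
F=F_0+\sum_j\big(f_j(\zeta)+\overline{f_j(\bar\zeta)}\big),\qquad f_j=\ii\sum_{l\ge1}b_{jl}z_j^l ,
\]
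where $(b_{jl})$ is real and summable. The function $g_j=F-f_j$ is holomorphic near $\gamma_j$. Expand $g_j(\zeta_j+r_j\cos s)=\sum_{l\geq0}g_{jl}\cos ls$. Then $\im F$ is constant on $\gamma_j$ exactly when
\[
b_{jl}+\im g_{jl}=0\qquad(l\ge1),
\]
and the constant is $\im g_{j0}$.

This is a linear equation for $(b_{jl})$. The $g_{jl}$ decay geometrically in $l$, uniformly for $(b_{jl})$ in the unit ball. So its operator is the identity plus a compact operator. The compact part is analytic in $(c,r)$, and it is $O(|r|^2)$ near $r=0$.

Suppose $F_0=0$. Then $\im F$ vanishes on $\R$ and at infinity. By $(*)$ it has no positive maximum or negative minimum on a slit. Hence $F=0$, each $f_j$ is entire, and all $b_{jl}$ vanish. The Fredholm alternative now gives a unique solution for every $F_0$, analytic in $(c,r)$. Its coefficients decay geometrically, which gives the extension across $|z_j|=1$.

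The coefficient of $\zeta^{-1}$ in $f_j$ is imaginary, so it cancels against the mirror term. For small $r$,
\[
z_j=\frac{r_j}{2(\zeta-\zeta_j)}+O(r_j^3),\qquad b_{j1}=-r_j\im F_0'(\zeta_j)+O(|r|^3),
\]
and the terms with $l\ge2$ contribute $O(|r|^4)$. This gives \eqref{dip}. It also gives \eqref{dip2}, since the leading part of $\overline{f_j(\bar\zeta)}$ is real at $\zeta_j$.
\end{proof}

Let $Y$ and $T$ be the functions given by Lemma \ref{slit} for $F_0=\zeta^2/2$ and $F_0=-\zeta^3$. By reflection, $d\zeta$, $dY$ and $dT$ are meromorphic on $\Sigma$. Their only poles are at $\infty$, and their $a$-periods vanish.

\begin{Lem}\label{cent}
(1) $\im Y'>0$ in $\D$.

(2) There is a real analytic map $c(r)$ on $(0,\infty)^\nu$ for which the slits are disjoint and $\im Y=n_j$ on $\gamma_j$. It extends analytically to a neighborhood of $r=0$, with $c_j(0)=p_j:=n_j/m_j$.
\end{Lem}

\begin{proof}
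(1) For real $t$, the differential $d(Y-t\zeta)$ has a triple pole, and hence $2\nu+1$ zeros. On each circle $|z_j|=1$, and on $\R$, the function $Y-t\zeta$ has constant imaginary part. Its real part has at least two critical points on each circle, and a minimum on $\R$. This accounts for all the zeros. So $Y'$ takes no real value in $\D$. Since $Y'\sim\zeta$ at infinity, (1) follows.

(2) Fix $r$. Let $\mathcal C$ be the open convex set of those $c$ for which slits of equal height are disjoint and are ordered, from left to right, as the numbers $n_j$. Put $\hat n_j(c)=\im Y|_{\gamma_j}$. By (1), $\im Y$ increases strictly along horizontal lines off the slits. So $\hat n$ maps $\mathcal C$ into the open convex set $\mathcal C'$ of vectors with the same strict orderings. We show that $\hat n:\mathcal C\to\mathcal C'$ is a proper local diffeomorphism.

Suppose that the derivative of $\hat n$ vanishes in a direction $\dot c\ne0$. We may assume that $c_*=\max_j\dot c_j>0$. Let $\dot Y$ be the variation of $Y$ at fixed $\zeta$, and put $X=\dot Y+c_*Y'$. Near $\gamma_j$,
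\[
X=\dot Y_j+(c_*-\dot c_j)Y',
\]
where $\dot Y_j$ is the variation at fixed $z_j$. The function $\dot Y_j$ is holomorphic near $|z_j|=1$, and real on this circle. The function $Y'$ is real on $\gamma_j$ away from the two ends. Thus $\im X=0$ on $\partial\D$ except at the ends of the slits, and $\im X$ is bounded below near these ends by (1). At infinity, $X=c_*\zeta+o(1)$. The minimum principle, with finitely many exceptional boundary points, gives $\im X>0$ in $\D$. This contradicts $(*)$ at a slit with $\dot c_j=c_*$.

For properness, write $\zeta=p+\ii m$ and consider $V=\im(Y-\zeta^2/2)$. It vanishes on $\R$, equals $\hat n_j-m_jp$ on $\gamma_j$, and has zero flux around each slit. By Green's formula, it minimizes the Dirichlet integral among functions that vanish on $\R$ and equal a constant minus $m_jp$ on each $\gamma_j$.

Compare $V$ with $-\chi_1(p)\chi_2(m)$. Here $\chi_2$ has compact support and equals $m$ for $0\le m\le\max m_j$. The function $\chi_1$ is $1$-Lipschitz, has slope $1$ on the projections of the slits, and has support of measure at most $C(r)$. This gives $\int|\nabla V|^2\le C(r)$, uniformly in $c$.

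The mean of $V$ on $\gamma_j$ is $\hat n_j-m_jc_j$. Integrating along vertical segments from $\R$ gives $|\hat n_j-m_jc_j|\le C(r)$. So $c$ is bounded when $\hat n$ is. Now let $\gamma_i$ and $\gamma_j$ have equal height and be at a small distance $\delta$. Integrating over the half-circles that join them gives
\[
|\hat n_i-\hat n_j|^2\log(1/\delta)\le C(r).
\]
So $\delta$ is bounded below when $\hat n$ stays in a compact subset of $\mathcal C'$.

A proper local diffeomorphism between convex open sets is a diffeomorphism. Hence $\hat n(c)={\bf n}$ has exactly one solution $c(r)\in\mathcal C$, and it is analytic in $r$. At $r=0$ we have $\hat n_j=m_jc_j$. The implicit function theorem there, together with uniqueness, gives the last assertion.
\end{proof}

From now on $c=c(r)$. Let $k=(m,n)$ be a normal index with $m>0$. Along the line $\im\zeta=m$, the function $\im Y$ increases from $-\infty$ to $+\infty$. It is constant only on slits, where it takes the values $n_j\neq n$. So there is a unique point $\zeta_k\in\D$ with
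\[
\im\zeta_k=m,\qquad \im Y(\zeta_k)=n .
\]
This point is analytic in $r$, also near $r=0$. Define
\[
\omega_j(r)=\im T|_{\gamma_j},\qquad \lambda_k^0(r)=\im T(\zeta_k),\qquad\lambda^0_{-k}=-\lambda^0_k .
\]
A real Laurent series which starts at $\zeta^{-2}$ has imaginary part $O(m|\zeta|^{-3})$. Therefore
\begin{equation}\label{asy}
\zeta_k=p+\ii m+O(|k|_*^{-3}),\qquad \lambda_k^0=\Omega(k)+O(|k|_*^{-1}).
\end{equation}
These estimates are locally uniform in $r$, and the remainders may be differentiated in $r$.

\subsection{Theta functions and Floquet solutions}

Apply the construction of Lemma \ref{slit} to $F_0=\ii\log\big(\overline{z_j(\bar\zeta)}/z_j(\zeta)\big)$. The term $-\ii\log z_j$ is real on $\gamma_j$, and we leave it out of $g_j$. Call the result $\ii A_j$. Then:
\begin{itemize}
\item $dA_j$ is holomorphic on $\Sigma$, with $a$-periods $2\pi\ii\delta_{jl}$;
\item $A_j(\infty)=0$, and $A_j(\bar\zeta)=-\overline{A_j(\zeta)}$ modulo $2\pi\ii$;
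\item $\re A_j$ is constant on each $\gamma_l$, and we denote this constant by $-B_{jl}/2$.
\end{itemize}
Thus $A=(A_j)$ is the Abel map and $-B$ is the period matrix. In particular $B$ is symmetric and positive definite. It is analytic in $r$. Near $r=0$, the off-diagonal entries of $B$ and the functions $e^{-B_{jj}/2}/r_j$ are analytic, and the latter equal $1/(4m_j)$ at $r=0$. Put
\[
\Theta(\theta)=\sum_{\ell\in\Z^\nu}e^{-\ell\cdot B\ell/2+\ii\ell\cdot\theta},\qquad U_r=-2D_x^2\log\Theta .
\]
By Poisson summation, $\Theta>0$ for real $\theta$. So $U_r$ is an even analytic profile. Both $\Theta$ and $U_r$ are analytic in $r$ also near $0$, where
\begin{equation}\label{small}
\Theta=1+O(|r|),\qquad U_r=-\sum_jm_jr_j\cos\theta_j+O(|r|^2).
\end{equation}

The differentials $d\zeta/2$, $dY/2$, $dT/2$ have $b$-periods $\ii{\bf m}$, $\ii{\bf n}$, $\ii\omega$. In terms of $z=\zeta/2$, their primitives are exactly $z$, $z^2+O(z^{-2})$ and $-4z^3+O(z^{-2})$. For these data, Krichever's theorem (\cite{Kr77}; see \cite[Chapter 3]{BBEIM}) states the following.

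\smallskip
\emph{Let $\theta=\varphi+\omega t+{\bf m}x+{\bf n}y$. Then $u=U_r(\theta)$ solves $(u_t+u_{xxx}+6uu_x)_x+3u_{yy}=0$. The function
\[
\psi(\zeta)=e^{(x\zeta+yY(\zeta)+tT(\zeta))/2}\,\frac{\Theta(\theta-\ii A(\zeta))}{\Theta(\theta)}
\]
satisfies
\[
\psi_y=\psi_{xx}+u\psi,\qquad \psi_t=-4\psi_{xxx}-6u\psi_x-3(u_x+\tilde u)\psi,
\]
where $\tilde u=2\partial_x\partial_y\log\Theta+{\rm const}$.}

\smallskip
In particular, $\F_0(U_r)=0$ with $\omega=\omega(r)$.

\begin{Rem}
By \cite{DN}, the real regular finite-gap solutions of KP-II come from $M$-curves. Half of an $M$-curve is conformally a slit half-plane, so the model above is no restriction. We do not use this fact.
\end{Rem}

Let $\psi^*$ be obtained from $\psi$ by changing the sign of $(x,y,t,\varphi)$. Since $u$ and $\tilde u$ are even,
\[
\psi^*_y=-\psi^*_{xx}-u\psi^*,\qquad \psi^*_t=-4\psi^*_{xxx}-6u\psi^*_x-3(u_x-\tilde u)\psi^* .
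\]
Take $\psi$ at $\zeta_k$ and $\psi^*$ at $\bar\zeta_k$, and put $f=\psi\psi^*$, $g=\psi_x\psi^*-\psi\psi^*_x$. The four equations give
\[
f_y=g_x,\qquad f_t+f_{xxx}+6uf_x+3g_y=0 .
\]
Hence $f_x$ solves the linearized KP-II equation. Explicitly,
\[
\frac{f_x}{\ii m}=e^{\ii(mx+ny+\lambda_k^0t)}\phi_k(\theta),
\]
where
\[
\phi_k=\Big(1+\frac{D_x}m\Big)\frac{\Theta(\theta-\ii A(\zeta_k))\,\Theta(\theta-\ii\overline{A(\zeta_k)})}{\Theta(\theta)^2}.
\]
The Fourier coefficients $\phi_k(\ell)$ are real, and they vanish when $m+\ell_x=0$. Put $\phi_{-k}(\ell)=\phi_k(-\ell)$.

Since $A(\zeta)=O(1/\zeta)$, \eqref{asy} gives
\begin{equation}\label{phi}
\phi_k=1+O(|k|_*^{-1}).
\end{equation}
This holds together with derivatives in $r$, locally uniformly in $r$, on a complex strip in $\theta$ that does not depend on $k$. For fixed $k$, we also have $\phi_k\to1$ as $r\to0$.

\subsection{Nondegeneracy}

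Define
\[
\Gamma_k(r)=\sum_{\ell:\,m+\ell_x\ne0}\frac{\phi_k(\ell)^2}{m+\ell_x},\qquad I_j(r)=\frac12\sum_{\ell_x\ne0}\frac{\ell_j(U_r)_\ell^2}{\ell_x}.
\]

\begin{Lem}\label{nd}
Let $\mu$ be transcendental. For almost every $r\in(0,\infty)^\nu$, the determinants $\det\partial_r\omega$ and $\det\partial_rI$, all the $\Gamma_k$, and all the divisors $\omega\cdot\ell+\lambda^0_\alpha-\lambda^0_{\alpha'}$ are nonzero.
\end{Lem}

\begin{proof}
These are countably many analytic functions on a connected set. It suffices to show that none of them vanishes identically near $r=0$. There $\Gamma_k\to1/m$. By \eqref{small}, $I_j=m_jr_j^2/4+O(|r|^3)$. This settles $\Gamma_k$ and $\det\partial_rI$.

For $k\neq\pm\kappa_j$, put
\[
\Delta_j(k)=\big[(p-p_j)^2+(m-m_j)^2\big]\big[(p-p_j)^2+(m+m_j)^2\big].
\]
At $\zeta=p+\ii m$,
\[
\im\frac{m_j}{(\zeta-p_j)^2+m_j^2}=-\frac{2mm_j(p-p_j)}{\Delta_j(k)} .
\]
To leading order, the factor $\im F_0'(\zeta_j)$ in \eqref{dip} equals $m_j$ for $Y$, and $-6p_jm_j$ for $T$. So the equation $\im Y(\zeta_k)=n$ gives
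\[
\re\zeta_k=p+\sum_j\frac{2m_j^2(p-p_j)}{\Delta_j(k)}r_j^2+O(|r|^3).
\]
By \eqref{dip2}, the same formula gives $c_i(r)$ if we take $k=\kappa_i$ and omit the term $j=i$. Substituting into $\im T$, we find
\begin{align*}
\lambda_k^0&=\Omega(k)-\sum_j\Xi_j(k)r_j^2+O(|r|^3),\\
\omega_i&=\Omega(\kappa_i)-\tfrac32m_ir_i^2-\sum_{j\ne i}\Xi_j(\kappa_i)r_j^2+O(|r|^3),
\end{align*}
where
\[
\Xi_j(k)=\frac{12\,m\,m_j^2\,(p-p_j)^2}{\Delta_j(k)} .
\]
Each $p-p_j$ is a rational multiple of $\mu$. Hence each $\Xi_j(k)$ is the value at $\mu$ of a rational function with rational coefficients, and this function tends to $0$ at infinity.

It follows that the coefficient of $r_j^2$ in a divisor is such a rational function, with limit $-\frac32m_j\ell_j$ at infinity. If $\ell_j\ne0$, this function is not zero, so it does not vanish at the transcendental number $\mu$. Likewise, the determinant of the matrix of coefficients of $r_j^2$ in $\omega_i$ has limit $\prod(-\frac32m_j)$, so it is nonzero. Therefore $\det\partial_r\omega\not\equiv0$.
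\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}

Fix a point $r$ as in Lemma \ref{nd}. Near it, we use $\omega$ as the parameter. Let $O$ be a small closed ball centered at $\omega(r)$, and put $U^0(\omega)=U_r$. Assumption A holds for small $\rho_0$.

\emph{Assumption C.} By \eqref{asy}, ${\rm Lip}\,\lambda^0_k\le C/|k|_*$. If a triple fails the first alternative, then $\ell$ and one of its two indices lie in a fixed finite set. So there are finitely many such triples. Their divisors are nonzero at the center of $O$. After shrinking $O$, they satisfy the second alternative.

\emph{Assumption B.} Define
\[
\Phi^0(\ell)e_k=\phi_k(\ell)e_{k+\pi\ell},\qquad \Phi^0e_j^-=D_jU^0,\qquad \Phi^0e_j^+=\partial_{\omega_j}U^0 .
\]
Let $N^0e_k=\lambda^0_ke_k$ and $N^0e^+_j=e_j^-$. The family $\Phi^0$ is even. The conjugacy equation holds on normal columns because $f_x$ solves the linearized equation. On tangential columns, it follows by differentiating $\F_0(U^0)=0$ in $\theta_j$ and in $\omega_j$. The bounds on $\Phi^0$ and $(\Phi^0-1_\perp)|m|$ follow from \eqref{phi}.

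It remains to invert $\Phi^0$. Put $\Phi^\dagger(\ell)=\Phi^0(-\ell)^{\rm T}$ and $\Gamma=\Phi^\dagger m^{-1}\Phi^0$. By \eqref{H}, $m^{-1}H_0(U^0)$ is Hermitian for real $\varphi$. Hence
\[
\oD\,\Gamma=(N^0)^{\rm T}\Gamma-\Gamma N^0 .
\]
Where no divisor vanishes, this forces $\Gamma(\ell)=0$ for all $\ell\ne0$. By Lemma \ref{nd} and continuity, $\Gamma=\Gamma(0)$ on all of $O$.

So $\Gamma$ is diagonal on normal indices, with entries $\Gamma_k$. By \eqref{phi}, $m\Gamma_k=1+O(|k|_*^{-1})$. On tangential indices, the two diagonal blocks vanish by parity, and the other two are $\partial_\omega I$ and its transpose. After shrinking $O$, all the $m\Gamma_k$ and $\det\partial_\omega I$ are bounded away from zero.

Therefore $\Gamma^{-1}\Phi^\dagger m^{-1}$ is a left inverse of $\Phi^0$. Since $|m|\le C\av\ell|m+\ell_x|$, it satisfies the required bounds for small $\rho_0$. For each real $\varphi$, \eqref{phi} shows that $\Phi^0(\varphi)-1_\perp$ is compact on square summable sequences. The kernel and the cokernel of $1_\perp$ both have dimension $2\nu$. So $\Phi^0(\varphi)$ has index $0$, and the left inverse is an inverse.

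\emph{Conclusion.} Choose a compact set of points as in Lemma \ref{nd} that fills $\Pi$ up to measure $\eta/2$. Cover it by finitely many of the neighborhoods just constructed, and apply Theorem \ref{kam} in each. For small $\eps$, this removes at most another $\eta/2$. The numbers $\omega\cdot\ell$ are among the divisors, so $\omega$ is rationally independent. This proves part (1).

Each $\Phi(\ell)$ shifts momentum by $\pi\ell$, and $\Phi^{\pm1}(\ell)$ decay exponentially. So $\Phi(\varphi)^{\pm1}$ are bounded in every Sobolev norm, uniformly in $\varphi$. The substitution $v=\Phi(\varphi+\omega t)w$ turns the linearized equation into $w_t=\ii Nw$. The normal components of $w$ keep their modulus, and the $E^+$ component is constant. The $E^-$ component is affine in $t$, and $\Phi E^-$ is spanned by the $D_jU$. This proves part (2). \qed

\medskip
For Corollary \ref{cor}, take $Q=0$ and $\eps=L^{-4}$, where $L$ is a large integer. Let $u$ be given by Theorem \ref{main} on a fixed cube $\Pi$. Then $L^2u(L^3t,Lx,L^2y)$ is defined on $\mathbb T^2_\mu$ and solves the equation of the corollary. Its amplitude is at least $cL^2$. \qed

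\section{Some technical lemmata}

\begin{Lem}\label{prod}
There are constants $C,c$ such that, for $s,s',s+s'\in\{0,1\}$ and $0<\sigma<\min\{1,\rho\}$,
\[
\|AB\|_{\rho-\sigma,s+s'}\le C\sigma^{-c}\|A\|_{\rho,s}\|B\|_{\rho,s'} .
\]
Moreover, $|AB|_{\rho,s'}\le|A|_{\rho,0}|B|_{\rho,s'}$. If $\|S\|_{\rho,0}\le1/2$, then
\[
\|(1+S)^{-1}-1\|_{\rho-\sigma,0}\le C\sigma^{-c}\|S\|_{\rho,0}.
\]
\end{Lem}

\begin{proof}
Let $k$ and $k'=k+\pi\ell$ lie in $\K$, with slopes $p$ and $p'=(mp+\ell_y)/(m+\ell_x)$. Then $|m|\le C\av\ell|m+\ell_x|$ and $1+|p'|\le C\av\ell(1+|p|)$. The same holds with $k$ and $k'$ exchanged. Also $h_{\pi\ell}\ge c\av\ell^{-3}$. Thus
\[
h_{\alpha'}/h_\alpha+h_\alpha/h_{\alpha'}\le C\av\ell^7\qquad\text{whenever }k(\alpha')=k(\alpha)+\pi\ell .
\]
It follows that $|AB|_{\rho-\sigma,s+s'}\le C\sigma^{-7}|A|_{\rho,s}|B|_{\rho,s'}$ for $|s|\le1$, with no loss if $s=0$. The first claim now follows from the Leibniz rule for $\Delta(AB)$. The last claim follows from the Neumann series and the identity
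\[
\Delta(1+S)^{-1}=-(1+S(\omega))^{-1}\,\Delta S\,(1+S(\omega'))^{-1}.\qedhere
\]
\end{proof}

For $k,k+\pi\ell\in\K$, put
\[
d_k(\ell)=\omega\cdot\ell+\Omega(k)-\Omega(k+\pi\ell).
\]

\begin{Lem}\label{big}
There is $C_1$ such that $|d_k(\ell)|\ge|k|_*^2/8$ whenever $\omega\in O$, $\ell_x\ne0$ and $|k|_*\ge C_1|\ell|^2$.
\end{Lem}

\begin{proof}
We use the identity
\[
\Omega(k+\pi\ell)-\Omega(k)-\Omega(\pi\ell)=\frac{3m\ell_x}{m+\ell_x}\Big[(m+\ell_x)^2+\Big(p-\frac{\ell_y}{\ell_x}\Big)^2\Big].
\]
The first factor has modulus at least $3/2$, since $m$ and $\ell_x$ are nonzero integers. For large $C_1$, the bracket is at least $|k|_*^2/8$, and $|\omega\cdot\ell-\Omega(\pi\ell)|\le C|\ell|^3\le|k|_*^2/16$.
\end{proof}

\section{The linearized equation at high frequencies}\label{s6}

We prove Proposition \ref{reg}. We construct $G$ one column at a time, as $G(\ell)e_k=\phi^k(\ell)e_{k+\pi\ell}$. It is enough to treat $m>0$ and to define the other columns by parity.

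Consider
\[
\mathcal E=\oD\,G-H_\eps(U)G+G\Omega_\eps .
\]
Leave aside for the moment the terms containing $K$ and $\beta$. By \eqref{H}, the $k$-th column of $\mathcal E$ is then
\begin{equation}\label{col}
\mathcal E^k=d_k(D)\phi^k+(m+D_x)(a\phi^k),
\end{equation}
restricted to the modes with $m+\ell_x\ne0$.

In this section, $X^k=O(t_k)$ means that
\[
\sum_\ell\av\ell^{10}e^{\rho|\ell|}\sup_k\frac{|X^k(\ell)|}{t_k}
\]
is bounded in terms of $\Lambda$, where $b$ is a sufficiently large absolute constant. Our aim is to arrange
\begin{equation}\label{aim}
\phi^k=1+O(|k|_*^{-1}),\qquad \mathcal E^k=O(h_k).
\end{equation}
Let $L_*$ be a large number, chosen below.

\medskip
{\bf Case 1}: $|k|_*<L_*$. Take $\phi^k=1$. There are finitely many such $k$, so \eqref{aim} holds.

\medskip
{\bf Case 2}: $|k|_*\ge L_*$ and $(1+|p|)^4>m^3$, so that $h_k=1$. Take $\phi^k(0)=1$ and
\[
\phi^k(\ell)=-\frac{(m+\ell_x)a_\ell}{d_k(\ell)}\qquad\text{if }\ell_x\ne0,\quad m+\ell_x\neq0,\quad C_1|\ell|^2\le|k|_* .
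\]
Set the other coefficients equal to zero. By Lemma \ref{big}, $\phi^k-1=O(|k|_*^{-1})$. Since $a_\ell=0$ when $\ell_x=0$,
\[
\mathcal E^k(\ell)=(m+\ell_x)a_\ell\,{\bf 1}_{C_1|\ell|^2>|k|_*}+(m+\ell_x)\big(a(\phi^k-1)\big)(\ell).
\]
In the first term $m\le C_1|\ell|^2$, and in the second $m/|k|_*\le1$. Hence $\mathcal E^k=O(1)$.

\medskip
{\bf Case 3}: $|k|_*\ge L_*$ and $(1+|p|)^4\le m^3$. Write $\partial=D_x$, and denote $\partial f$ by $f'$. Let $\av f_x$ be the projection of $f$ on the modes with $\ell_x=0$. It commutes with Fourier multipliers, and $\av{f'}_x=0$. We look for
\[
\phi^k=\Big(1+\frac\partial m\Big)\chi,\qquad \chi=1+\frac{\chi_1}m+\frac{\chi_2}{m^2}+\frac{\chi_3}{m^3}+\frac{\chi_4}{m^4}.
\]
This function has no modes with $m+\ell_x=0$.

The product $(m+\ell_x)d_k(\ell)$ is a polynomial in $m$, $p$ and $\ell$:
\begin{multline*}
(m+\ell_x)d_k(\ell)=-3m^3\ell_x-6m^2\ell_x^2+m\big(\omega\cdot\ell+6p\ell_y-3p^2\ell_x-4\ell_x^3\big)\\
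+\ell_x\,\omega\cdot\ell-\ell_x^4+3\ell_y^2 .
\end{multline*}
Introduce the derivation $\T=\oD+6pD_y-3p^2\partial$. Then \eqref{col} becomes
\[
m\,\mathcal E^k=\big(-3m^3\partial+m^2\mathcal L_2+m\mathcal L_1+\mathcal L_0\big)\chi,
\]
where
\begin{align*}
\mathcal L_2f&=af-6f'',\\
\mathcal L_1f&=\T f-4f'''+af'+(af)',\\
\mathcal L_0f&=\oD f'-f''''+3D_y^2f+(af')' .
\end{align*}
Put $\chi_0=1$ and $\chi_{-1}=\chi_{-2}=0$. The terms of order $m^2,m,1,m^{-1}$ vanish if
\begin{equation}\label{rec}
3\chi_j'=\mathcal L_2\chi_{j-1}+\mathcal L_1\chi_{j-2}+\mathcal L_0\chi_{j-3},\qquad j=1,2,3,4 .
\end{equation}
Each of these equations is solvable exactly when its right side has zero $x$-mean. No small divisor appears, because $|\ell_x|\ge1$ on the modes where $\partial$ is inverted.

Since $\av a_x=0$, we can write $a=3g'$ with $\av g_x=0$. The first two equations are $3\chi_1'=3g'$ and $3\chi_2'=3gg'-3g''$. We take
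\[
\chi_1=g,\qquad\chi_2=\tfrac12g^2-g' .
\]
In the third equation, the two terms containing $(g')^2$ cancel:
\[
a\chi_2+ag'=\tfrac12ag^2=\big(\tfrac12g^3\big)' .
\]
The remaining terms are derivatives, apart from $\T g$, which has zero $x$-mean. We obtain
\[
\chi_3=\tfrac16g^3-gg'+\tfrac23g''+\tfrac13\partial^{-1}\T g .
\]
The $x$-mean of the right side of the fourth equation is
\begin{align*}
\av{a(\chi_3+\chi_2')+\T\chi_2}_x
&=\av{g'\big(\tfrac12g^3-g''+\partial^{-1}\T g\big)}_x+\av{g\,\T g}_x\\
&=-\av{g\,\T g}_x+\av{g\,\T g}_x=0 .
\end{align*}
So \eqref{rec} also has a solution $\chi_4$, which we choose with zero $x$-mean.

The functions $\chi_1,\chi_2$ do not depend on $p$, and $\chi_3,\chi_4$ have degree at most $2$ in $p$. What is left of $m\mathcal E^k$ consists of terms of order $m^{-2},m^{-3},m^{-4}$, of degree at most $4$ in $p$. Their coefficients are polynomial expressions in $a$, $\omega$ and the operators $D_j$, $\partial^{-1}$. Hence
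\[
\mathcal E^k=O\big((1+|p|)^4m^{-3}\big)=O(h_k).
\]
In this case $p^2\le m^2$ and $|k|_*\le2m$, so also $\phi^k-1=O(|k|_*^{-1})$. This completes the proof of \eqref{aim}.

\medskip
We return to the two omitted terms. The rotation adds
\[
\eps\beta\big((m+\ell_x)^{-1}-m^{-1}\big)\phi^k(\ell)
\]
to $\mathcal E^k(\ell)$. This vanishes for $\ell=0$, and it is $O(|m|^{-3})$ by \eqref{aim}. The other term is the product of the family with entries $\eps(m+\ell_x)K(\ell,k)=O(|m|^{-3})$ and the family $G$. It is $O(h_k)$ by the comparison of weights in the proof of Lemma \ref{prod}. Thus $|\mathcal E|_{\rho,1}\le C$.

The constant in the first bound of \eqref{aim} does not depend on $L_*$. So $|G-1|_{\rho,0}\le C/L_*$, and we choose $L_*$ to make this at most $1/2$. Then $G$ is invertible, and $W=-G^{-1}\mathcal E$ satisfies \eqref{GW} with $|W|_{\rho,1}\le C$.

The division into cases and the cutoff in Case 2 do not depend on $(U,\omega,\eps)$. The formulas are polynomial in $a$, $K$ and $\eps$. They depend on $\omega$ either polynomially or through $1/d_k(\ell)$ in the range of Lemma \ref{big}. So the same bounds hold for the first two derivatives. This proves Proposition \ref{reg}. \qed

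\end{document}
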